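# CAT(−1) actions that attain the conformal dimension are symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a non-elementary hyperbolic group act convex cocompactly on a CAT(−1) space. We prove that the Hausdorff dimension of the limit set equals the Ahlfors regular conformal dimension of the boundary of the group if and only if the group acts cocompactly on an isometrically embedded rank one symmetric space.

## 1. Introduction

Let a non-elementary hyperbolic group $\Gamma$ act convex cocompactly on a proper CAT(−1) space $X$. The limit set $\Lambda$ carries Bourdon's metric $e^{-(x|y)_p}$. This metric is Ahlfors regular, and its dimension is the critical exponent of the action [B1, Co]. Hence
$$\dim_H\Lambda\ \ge\ \operatorname{Cdim}\partial\Gamma ,$$
where Cdim is the infimum of the dimensions of the Ahlfors regular metrics in the quasisymmetry class.

The problem is to describe the case of equality. We normalize rank one symmetric spaces of noncompact type to have maximal curvature $-1$. Equality was known to force an invariant symmetric subspace under each of the following additional hypotheses.

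- $\Gamma$ is a uniform rank one lattice: Bourdon [B2] and Bonk–Kleiner [BK2], after Bowen [Bo] and Hamenstädt [H]. By [BK3] this also covers $\partial\Gamma\cong S^2$.
- $\dim_H\Lambda$ equals the topological dimension of $\Lambda$: Bonk–Kleiner [BK1, BK2].
- $X$ is itself symmetric: Bonk–Kleiner [BK3] for real hyperbolic space, and David–Kinneberg [DK] in general.

We remove all additional hypotheses.

**Theorem A.** *One has $\dim_H\Lambda=\operatorname{Cdim}\partial\Gamma$ if and only if $X$ contains a $\Gamma$-invariant isometric copy of a rank one symmetric space on which $\Gamma$ acts cocompactly.*

For example, the volume entropy of a closed manifold with sectional curvature $\le-1$ equals the conformal dimension of its boundary only if the manifold is locally symmetric.

A metric is *Ptolemaic* if $d(x,y)d(z,w)\le d(x,z)d(y,w)+d(x,w)d(y,z)$ for all quadruples. A map is *Möbius* if it preserves cross-ratios. Bourdon's metrics are Ptolemaic [FS], and Theorem A follows from a statement about boundaries alone.

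**Theorem B.** *Let $(Z,d)$ be a compact, Ptolemaic, Ahlfors $Q$-regular metric space with $Q=\operatorname{Cdim}Z>1$. Suppose that a discrete group $\Gamma$ acts minimally on $Z$ by Möbius maps, and properly and cocompactly on distinct triples. Then $Z$ is Möbius equivalent to the boundary of a rank one symmetric space.*

**Method.** We adapt the idea of Miao and Schroeder's flat strip theorem [MS]. In a Ptolemaic space filled by lines, convexity forces Busemann functions to be affine. Blow-ups then have a linear structure, which must be Euclidean, and estimates for small quadrilaterals telescope to exact identities. Here the blow-ups are the inversions of $Z$ itself.

The new steps show that the distance to the power $2-Q$ is a Green function, and then derive a closed system of differential equations for the distance. We also use Buyalo and Schroeder's observation that Busemann functions are derivatives of inverted distances [BS].

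### Results used

**(T1)** Under the hypotheses of Theorem B, $Z$ is $Q$-Loewner [BK3, Theorem 1.3]. Hence it is quasiconvex, has no cut point, and satisfies a $(1,Q)$-Poincaré inequality [HK].

**(T2)** A complete doubling space with a Poincaré inequality is covered, up to a null set, by countably many *patches*. Each patch has a Lipschitz map $\varphi$ to some $\mathbb R^j$, with $j$ bounded. Every Lipschitz function is differentiable with respect to $\varphi$ almost everywhere on the patch [Ch].

**(T3)** At almost every point of a $j$-dimensional patch, the rescalings of the space and of $\varphi$ subconverge in the pointed measured Gromov–Hausdorff sense. The limit map is 1-Lipschitz into a $j$-dimensional normed space. For each unit vector $v$, the limit measure is an integral of arclength measures on geodesic lines along which the limit map has constant velocity $v$. This is the blow-up theorem in the introduction of [CKS].

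**(T4)** Let $Y$ be an unbounded, locally compact, complete, connected metric space. Suppose the Möbius group of $Y\cup\{\infty\}$ is 2-transitive. Then $Y$ is isometric to the punctured boundary of a rank one symmetric space, with its parabolic visual metric raised to a power $\alpha\in(0,1]$ [FL, Theorem 1.2].

**(T5)** Let $S$ be a rank one symmetric space and $X$ a CAT(−1) space. Every Möbius embedding $\partial S\to\partial X$ extends to an isometric embedding $S\to X$ [B2, Theorem 0.1].

Until the final proof we assume the hypotheses of Theorem B. Implicit constants depend only on $(Z,d,\Gamma)$.

## 2. Charts and linear functions

A *chart* is a set $Z_\omega=Z\setminus\{\omega\}$ with the Ptolemaic metric
$$|xy|=\frac{d(x,y)}{R\,d(x,\omega)\,d(y,\omega)},\qquad R>0,$$
and its $Q$-dimensional Hausdorff measure $\mu$. We write $d_y=|\cdot\,y|$. For a point $x$ of a given chart, $Z_x$ denotes the chart with
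$$|ab|_x=\frac{|ab|}{|ax|\,|bx|},\qquad |a\omega|_x=\frac1{|ax|}.$$

The group $\Gamma$ acts on the space of pointed charts $(\omega,o,R)$, carrying each chart isometrically to its image. This action is proper and cocompact, because the action on triples is. Thus any sequence of pointed charts has a subsequence that converges after applying elements of $\Gamma$. We refer to this as *compactness*.

In particular, all charts are $Q$-regular and satisfy a Poincaré inequality, with uniform constants. Hence, for locally Lipschitz $f$,
$$|f(x)-f(x')|\lesssim |xx'|\operatorname*{ess\,sup}_{B(x,C|xx'|)}\operatorname{Lip}f. \tag{1}$$

A *line* is an isometric embedding $\ell:\mathbb R\to Z_\omega$. By Ptolemy's inequality, distance functions and Busemann functions are convex along lines. If $x=\ell(0)$, then $\tau\mapsto\ell(1/\tau)$ is a line of $Z_x$ through $\omega$.

Let $k\ge1$ be the largest dimension of a patch of positive measure. A *ruling* of a chart consists of the following data.

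- A 1-Lipschitz map $\pi$ to a $k$-dimensional normed space $E$, called a *ruling map*.
- For each unit $v\in E$, a measure $\nu_v$ on the lines *of velocity $v$*, that is, those with $(\pi\circ\ell)'=v$. It is invariant under time shifts, and its image under $\ell\mapsto\ell(0)$ is $\mu$.

**Lemma 1.** *Every chart has a ruling. For any ruling:*

*(a) For every unit $v$, every point lies on a line in $\operatorname{supp}\nu_v$.*

*(b) A locally Lipschitz $f$ has, almost everywhere, a differential $Df\in E^*$ with respect to $\pi$, and $\|Df\|=\operatorname{Lip}f$. Write $X_vf=Df(v)$. If $f$ has compact support, then $\int X_vf\,d\mu=0$.*

*Proof.* By compactness, a measured blow-up of a chart is a chart. So (T3), integrated over time shifts, gives a ruling of some chart. Rulings subconverge along convergent sequences of charts, by Arzelà–Ascoli and weak compactness of measures. Hence the set of $\omega$ admitting a ruling is closed, nonempty and invariant. By minimality it is $Z$.

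The map $\ell\mapsto\ell(0)$ is proper, which gives (a). By (a), $\operatorname{Lip}(\alpha\pi)=\|\alpha\|$ everywhere for $\alpha\in E^*$. So the differential of $\pi$ in any patch is onto, and it is invertible because $k$ is maximal. This gives differentiability with respect to $\pi$. The formula for the norm follows from (a). The integral vanishes by shift invariance. ∎

Let $e_i$ be a basis of $E$ that is orthonormal for the John ellipsoid, and use the dual inner product on $E^*$. Define $\Delta=\sum X_{e_i}^2$ weakly, through the form $\int\langle Df,D\phi\rangle\,d\mu$. By Lemma 1(b), this form does not depend on the ruling.

*Harmonic* means locally Lipschitz with $\Delta f=0$. The components of $\pi$ are harmonic. Equations and bounds for $\Delta f$ pass to locally uniform limits of uniformly Lipschitz functions, since the differentials converge weak-$*$. In terms of $Z_\omega$, the form of $Z_x$ is
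$$\int d_x^{\,4-2Q}\langle Df,D\phi\rangle\,d\mu. \tag{2}$$

Call $x\in Z_\omega$ *regular* if every $d_y$ with $y\ne x$ is differentiable at $x$. For such $x$ put
$$P(x,y)=D(\log d_y)(x)\in E^*,\qquad P(x,\omega)=0.$$

**Lemma 2.** *Almost every $x$ is regular. If $x$ is regular, then $P(x,\cdot)$ is a ruling map of $Z_x$, and it is the only one up to affine isometry.*

*Proof.* The triangle inequality in $Z_x$ gives
$$\operatorname{Lip}_y\log\frac{|x'y|}{|xy|}\le\frac{|xx'|}{|xy|\,|x'y|}. \tag{3}$$
So it suffices to test regularity on a countable dense set of $y$. This proves the first claim.

Let $x$ be regular, and consider functions on $Z_x$ modulo constants. Every Busemann function of $Z_x$ is a limit, as $z\to x$, of
$$|yz|_x-|\omega z|_x=\frac{|yz|/|yx|-1}{|zx|}.$$
It therefore belongs to $\mathcal B=\{P(x,\cdot)(v):v\in E\}$. Conversely, let $z$ run along a line of velocity $v$ through $x$. This shows that $P(x,\cdot)(v)$ is a Busemann function whenever $\|v\|=1$. Thus $\mathcal B$, with the Lipschitz norm, is isometric to $E$.

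Let $\pi':Z_x\to E'$ be a ruling map. Along any line, all members of $\mathcal B$ are differentiable outside a countable set. By shift invariance, some point $o$ lies on $k$ lines with independent velocities along which all members of $\mathcal B$ are differentiable at $o$. These derivatives define a linear map $J:\mathcal B\to E'^*$.

Normalize $\pi'(o)=0$. Given a unit $\alpha\in E'^*$, take a line through $o$ whose velocity $w$ has $\alpha(w)=1$. Its Busemann functions, normalized at $o$, satisfy $b^\pm\ge\mp\alpha\pi'$ with equality at $o$. Hence $Jb^\pm=\mp\alpha$.

So $J$ is onto, and therefore injective. It follows that $b^++b^-=0$, and then $b^-=\alpha\pi'$. Thus $\mathcal B=E'^*\circ\pi'$ isometrically, which is the assertion. ∎

## 3. The Green function

Put $G_x=d_x^{2-Q}/(2-Q)$, or $G_x=\log d_x$ if $Q=2$.

**Lemma 3.** *The function $G_x$ is harmonic away from $x$. Equivalently,*
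$$\Delta d_x=(Q-1)|Dd_x|^2/d_x. \tag{4}$$

*Proof.* Let $\phi$ be Lipschitz with compact support. For $x\notin\operatorname{supp}\phi$ put $f_x=\log d_x$ and
$$I(x)=\int\big(\langle Df_x,D\phi\rangle+(Q-2)|Df_x|^2\phi\big)\,d\mu .$$
We must show that $I=0$.

By (3), $I$ is locally Lipschitz. Let $x$ be regular, and move it along a line of velocity $v$. The difference quotients of $f_x$ are uniformly Lipschitz on $\operatorname{supp}\phi$ and converge to $b=P(x,\cdot)(v)$. Therefore
$$X_vI(x)=\int\langle Db,\,D\phi+2(Q-2)\phi\,Df_x\rangle\,d\mu=\int d_x^{\,4-2Q}\langle Db,D(d_x^{\,2Q-4}\phi)\rangle\,d\mu .$$
This vanishes by (2) and Lemma 2. By (1), $I$ is locally constant. Also $I(x)\to0$ as $x\to\omega$.

Since $Z$ has no cut point, for any $y\ne x$ there is a path from $x$ to $\omega$ that avoids a ball about $y$. Thus $I(x)=0$ for all $\phi$ supported in that ball. A partition of unity finishes the proof. ∎

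Lemma 3 and (2) give the *Kelvin transform*: $f$ is harmonic in $Z_x$ if and only if $d_x^{2-Q}f$ is harmonic in $Z_\omega$.

**Lemma 4.** *Suppose $f\ge0$ is harmonic on a whole chart and convex along the lines of a ruling. Then $f$ is constant.*

*Proof.* Each $X_{e_i}^2f$ is a nonnegative measure, obtained by integrating second derivatives over lines. The sum of these measures is zero. So $f$ is affine along almost every line in each direction $e_i$. Being nonnegative, it is constant along these lines. Hence $Df=0$, and (1) applies. ∎

**Lemma 5.** *Every point is regular. The functions $P(\cdot,y)$ have a common modulus of continuity on $\{1/2\le d_y\le2\}$, over all charts and all $y$.*

*Proof.* By (4), Busemann functions are harmonic. For any line, $b^++b^-$ is nonnegative and vanishes on the line. By Lemma 4 it vanishes everywhere.

Apply this in $Z_x$ to the inversion of a line $\ell$ through $x=\ell(0)$. It says that $d_y\circ\ell$ is differentiable at $0$ for every $y\neq x$.

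Two lines of velocity $v$ through $x$ can be concatenated at $x$. The result is again a line, because $\pi$ is 1-Lipschitz. Hence the derivative depends only on $x$, $y$ and $v$.

If convex functions converge to a differentiable function, their derivatives converge. So the derivative is jointly continuous in $x$, $y$, $v$, the chart and the ruling. It equals $X_vd_y$ almost everywhere. Thus $Dd_y$ has a continuous representative, and (1) gives differentiability at every point other than $y$. Uniformity follows from compactness. ∎

**Lemma 6.** *Let $f$ be harmonic on $B(o,4)$ with $|f|\le1$. Then on $B(o,1)$*
$$f=\int_{2\le|oz|\le3}G_z\,h(z)\,d\mu(z),\qquad |h|\lesssim1. \tag{5}$$
*Moreover, $Df$ is Hölder continuous on $B(o,1)$, with uniform exponent and constant.*

*Proof.* We have $|DG_x|\lesssim d_x^{1-Q}$. Cutting off near $x$ shows that $\int\langle DG_x,D\phi\rangle\,d\mu=0$ whenever $\phi(x)=0$. Hence $\Delta G_x=\kappa(x)\delta_x$. A radial test function gives
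$$\kappa(x)=\int_{1<d_x<2}d_x^{1-Q}|Dd_x|^2\,d\mu\gtrsim1 .$$
The lower bound uses Lemma 5 and the fact that $\|Dd_x\|=1$ on lines through $x$.

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put $\phi_R=\chi(d_o/R)$. By (4), $|\Delta\phi_R|\lesssim R^{-2}$. For large $R$,
$$|\kappa(x)-\kappa(x')|=\Big|\int(G_x-G_{x'})\Delta\phi_R\,d\mu\Big|\lesssim |xx'|/R .$$
So $\kappa$ is constant.

Now (5) holds with $\kappa h=f\Delta\phi_1+2\langle Df,D\phi_1\rangle$. Caccioppoli's inequality bounds $\|h\|_1$. Differentiating (5) then gives an interior gradient bound for harmonic functions. Applying that bound on smaller balls gives $|h|\lesssim1$.

By (5) and Lemma 5, $Df$ has a uniform modulus of continuity. Apply this, rescaled, to $f$ minus an affine function of $\pi$, and use (1). We obtain $\theta>0$ such that the oscillation of $Df$ on $B(x,\theta r)$ is at most half its oscillation on $B(x,r)$. Iteration gives the Hölder estimate. ∎

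### Two charts

Let $x$ vary in a chart $(\omega,R)$ with target space $E$. Let $y\ne x$ vary in a second chart $(\omega',R')$ with target space $E'$. Put
$$F(x,y)=\log\frac{d(x,y)}{\sqrt{RR'}\;d(x,\omega)\,d(y,\omega')}.$$
If the two charts coincide, then $F=\log|xy|$. In general $D_xF=P$, and we put $P'=D_yF$.

Near $y$, the metric of $Z_x$ is infinitesimally $e^{-2F}$ times the metric of the second chart. Lemmas 1, 2 and 6 and the Kelvin transform therefore give
$$A:=D_yP=e^{-2F}O,\qquad D_xP'=A^T, \tag{6}$$
where $O(x,y):E'\to E^*$ is a linear isometry. It is jointly continuous, and locally Hölder in each variable.

The map $O(x,\cdot)$ is the transition between the ruling maps of $Z_{\omega'}$ and $Z_x$. In particular, when $\omega\neq\omega'$, both $O(\omega',\cdot)$ and $O(\cdot,\omega)$ are constant. Changing the charts multiplies $O$ on the left by an isometry depending only on $x$, and on the right by one depending only on $y$.

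Subscripts $s$ and $t$ will denote derivatives along curves $x(s)$ and $y(t)$.

## 4. Second derivatives along lines

For a line $\ell$ and a point $y$, write $\lambda=d_y\circ\ell$. The next lemma is an analogue of the Abresch–Gromoll excess estimate [AG].

**Lemma 7.** *We have $0\le\lambda''\lesssim1/\lambda$ wherever $\lambda>0$.*

*Proof.* Let $x=\ell(0)$, $t>0$ and $T=1/t$. On $Z_x$ consider
$$c^t(y)=\frac{\lambda(t)+\lambda(-t)-2\lambda(0)}{t^2\lambda(0)}=T\big(|y\,\ell(t)|_x+|y\,\ell(-t)|_x-2T\big). \tag{7}$$
This function is convex along lines and satisfies $0\le c^t\le2T|y\omega|_x$. By (4), $0\le\Delta c^t\lesssim1$ on $B(\omega,T/2)$. It suffices to prove that $c^t\lesssim|y\omega|_x^2$.

Suppose not. Then for each $n$ there is such a function $c_n$ with $\max_{\bar B(\omega,r)}c_n\ge nr^2$ for some $r>0$. Let $r_n$ be the largest such $r$, so that $r_n\le 2T_n/n$. Divide the metric by $r_n$ and the function by $nr_n^2$.

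The new functions vanish at the base point and reach $1$ on the closed unit ball. They are at most $r^2$ on balls of radius $r>1$. By convexity they are locally uniformly Lipschitz. Their Laplacians are $O(1/n)$ on balls of radius $n/4$. A limit, taken together with the charts and rulings, contradicts Lemma 4. ∎

By (5), harmonic functions satisfy the corresponding bound on second derivatives along lines.

Let $\ell$ have velocity $v$, and put $x=\ell(0)$. Take $Z_x$, with ruling map $P(x,\cdot)$, as the second chart. Then $F(\ell(s),y)=\log(\lambda(s)/\lambda(0))$ and $O(x,\cdot)=I$. By the Kelvin transform,
$$y\mapsto s^{-1}\big(e^{(2-Q)F(\ell(s),y)}P(\ell(s),y)-P(x,y)\big) \tag{8}$$
is harmonic on $Z_x\setminus\{\ell(s)\}$.

By Lemma 7, the $v$-component of (8) is locally bounded as $s\to0$. Hence so is its differential. Since $D_yF_s=e^{-2F}O^Tv$, we obtain, locally uniformly in $y$,
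$$O(\ell(s),y)^Tv=v+O(s). \tag{9}$$

Call $\ell$ *good* if $\lambda''(0)$ exists for all $y$ in a fixed countable dense set. Almost every time shift of any line is good. For good $\ell$, the difference quotients of $F_s$ converge locally uniformly in $y$, by (9). So
$$c(y)=F_{ss}+F_s^2=\lambda''(0)/\lambda(0)=\lim_{t\to0}c^t(y)$$
is defined on all of $Z_x$. By (4), (7) and Lemma 5,
$$0\le c\lesssim|y\omega|_x^2,\qquad \Delta c\ \text{is constant}.$$

**Lemma 8.** *The space $E$ is Euclidean. Identify $E$ with $E^*$, and let $\perp$ denote projection to $v^\perp$. For a good line, $c$ is constant along the lines of $Z_x$ of velocity $v$, and*
$$c\ge|P(x,\cdot)^\perp|^2,\qquad\Delta c=2(Q-1).$$

*Proof.* Let $K$ be the compact group of linear isometries of $E$. Suppose that $w\in E^*$ annihilates the tangent space at $v$ of the orbit $Kv$. By (9), $w(O^Tv)=w(v)+O(s^2)$. Taking $X_w$ in the variable $y$, we get
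$$X_w\frac{F_s(s,\cdot)-F_s(0,\cdot)}s\longrightarrow-2F_s(0,\cdot)\,w(v)=-X_w\big(F_s(0,\cdot)^2\big).$$
So $c$ is constant along lines in the direction $w$.

Choose a Euclidean norm $|\cdot|_0\le\|\cdot\|$ on $E^*$, with equality at a unit vector $u$. Let $v=\langle u,\cdot\rangle_0$, a unit vector of $E$. For $y=\ell(t)$ we have $d_y\ge|u(\pi-\pi(y))|$, with equality at $x$. Hence $P(x,\ell(t))=-u/t$. Since $P=P(x,\cdot)$ is 1-Lipschitz on $Z_x$, (7) gives
$$c\ge\lim_{T\to\infty}T\big(|P+Tu|_0+|P-Tu|_0-2T\big)=\operatorname{dist}_0(P,\mathbb Ru)^2 .$$
As $c(\omega)=0$, every $w$ as above is a multiple of $u$. Thus $\dim Kv\ge k-1$.

If $k\ge2$, the orbit is therefore open and closed in the unit sphere. So $K$ is transitive on the sphere, and $E$ is Euclidean. For $k=1$ this is trivial. The argument now applies to every unit $v$, with $u=v$, and gives the first two assertions about $c$. The value of $\Delta c$ follows from (4) and (7). ∎

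**Lemma 9.** *Through each point there is exactly one line of each velocity. There is $N>0$ such that on these lines*
$$(1-\lambda'^2)\,\lambda^N\ge\operatorname{dist}(y,\ell)^N. \tag{10}$$

*Proof.* Disintegrate $\nu_v=\int\nu_{v,x}\,d\mu(x)$. By convexity, $X_v^2d_y\le\Delta d_y$. Hence (4) gives, for almost every $x$,
$$\int c(y)\,d\nu_{v,x}(\ell)\le(Q-1)|P(x,y)|^2 .$$
This holds first for a countable dense set of $y$, and then for all $y$ by continuity.

So for $\nu_v$-almost every $\ell$, the function $c$ vanishes on $\{P(x,\cdot)=0\}$. By Lemma 8 it vanishes on $\{P^\perp=0\}$.

The function $c-(Q-1)|P|^2/k$ is harmonic of quadratic growth. By (5) at large scales, $c$ therefore has uniformly bounded second derivatives along lines. Every $y$ is joined to $\{P^\perp=0\}$ by a line segment of length $|P^\perp|$. Since $c\ge0$, it follows that $c\lesssim|P^\perp|^2$.

Consequently there is $N$ such that $2\lambda\lambda''\le N(1-\lambda'^2)$ on almost every line, at almost every time, for every $y$ off the line. The derivative of the left side of (10) then has the sign of $\lambda'$. So the left side is smallest where $\lambda$ is smallest. This proves (10) for almost every line, and by continuity on $\operatorname{supp}\nu_v$.

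Let $\ell\in\operatorname{supp}\nu_v$, and let $y\ne\ell(0)$ lie on another line of velocity $v$ through $\ell(0)$. Then $|\lambda'(0)|=1$, so $y\in\ell$ by (10). Lemma 1(a) finishes the proof. ∎

From now on, "line" means a line of constant velocity. Write $x\cdot tv$ for the point at time $t$ on the line of velocity $v$ through $x$. These flows preserve $\mu$. By uniqueness they depend continuously on all data, including the chart.

A *circle* is a line together with $\omega$. Since $P(x,x\cdot tv)=-v/t$, a circle is a line in the chart of each of its points.

## 5. A Riccati equation

Let Hess denote either the full Hessian $(X_{e_i}X_{e_j})$ or its symmetric part, in the sense of distributions.

**Lemma 10.** *Suppose that $|\operatorname{Hess}G_z|\lesssim d_z^{-Q}$ away from $z$, in all charts. Then for almost every $\omega$, every harmonic function of at most quadratic growth on $Z_\omega$ has constant* Hess.

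By Lemma 7, the hypothesis holds for the symmetric Hessian.

*Proof.* The Bowen–Margulis–Sullivan measure
$$d(\omega,o)^{-2Q}\,d\mathcal H^Q(\omega)\,d\mathcal H^Q(o)\,dR/R$$
on pointed charts is $\Gamma$-invariant. It induces a finite measure $m$ on the quotient, which is invariant under scaling of $R$. For $\rho<1$ put
$$\theta_\rho(\omega,o,R)=\int_{2\le|oz|\le3}\ \operatorname*{avg}_{x,x'\in B(o,\rho)}\big|\operatorname{Hess}G_z(x)-\operatorname{Hess}G_z(x')\big|\,d\mu(z).$$
These functions are uniformly bounded and $\Gamma$-invariant. They are Borel, because the Hessians are almost everywhere limits of difference quotients along the flows.

By Lebesgue differentiation and Fubini, $\int\theta_\rho\,dm\to0$ as $\rho\to0$. Scale invariance of $m$ and Fatou's lemma give
$$\liminf_{n\to\infty}\theta_{1/n}(\omega,o,nR)=0\quad\text{almost everywhere.}$$

Let $f$ be harmonic of quadratic growth, and apply (5) at scale $nR$. The mean oscillation of $\operatorname{Hess}f$ on the unit ball of $(\omega,o,R)$ is at most $C_f\,\theta_{1/n}(\omega,o,nR)$. For almost every $\omega$, it therefore vanishes for almost every $(o,R)$. ∎

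**Proposition 11.** *Each chart has symmetric operators $S_v$ on $E$, quadratic in $v$, with the following properties. For unit $v$,*
$$S_vv=0,\qquad S_v\ge I\ \text{on } v^\perp,\qquad\operatorname{tr}S_v=Q-1 .$$
*Let $x(s)$ and $y(t)$ be lines of velocities $v$ and $w$ in two charts, with operators $S$ and $S'$. Wherever $x(s)\ne y(t)$,*
$$F_{ss}+F_s^2=\langle S_vP,P\rangle, \tag{11}$$
$$(O^Tv)_s=2O^TS_vP,\qquad (Ow)_t=2OS'_wP',\qquad O^TS_vO=S'_{O^Tv}. \tag{12}$$

*Proof.* Fix $v$. For almost every $x$, Lemma 10 shows that $c$ has constant symmetric Hessian on $Z_x$. The function $c$ and its differential vanish on $\{P=0\}$, and every point is joined to this set by a line. Hence $c=q_{x,v}(P)$ for a quadratic form $q_{x,v}$. By Lemma 8, its operator $S_{x,v}$ has the three listed properties.

We show that $q_{x,v}$ does not depend on $x$. Put $M=S_{x,v}-v\otimes v$ and $M'=S'_{y,w}-w\otimes w$. On almost every pair of lines,
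$$F_{ss}=\langle MP,P\rangle,\qquad F_{tt}=\langle M'P',P'\rangle .$$
Here $M$ is a bounded measurable function of $s$ alone, and $M'$ of $t$ alone. The second identity holds for all $x$. Integrate it in $t$ and differentiate in $x$. This gives
$$P_{tt}=2AM'P'. \tag{13}$$
Therefore, as distributions,
$$F_{sstt}=2\langle MAw,Aw\rangle+4\langle MP,AM'P'\rangle .$$
Computing in the other order gives the same last term. Comparing the first terms,
$$q_{x,v}(Ow)=q'_{y,w}(O^Tv) \tag{14}$$
for almost every $(x,y)$, and for all $v,w$ in countable dense sets.

Fix a generic $y$. Finitely many $w$ determine $q_{x,v}$ through (14). So $q_{x,v}$ has a version that is continuous in $x\ne y$ and quadratic in $v$. Two choices of $y$ cover the chart. The same holds for $q'$, and hence (14) holds everywhere.

Now take $\omega'\neq\omega$ and $y=\omega$. Since $O(\cdot,\omega)$ is constant, $q_{x,v}$ is independent of $x$. By continuity, (11) and (13) hold on all lines. Equation (13) is the second identity in (12), and the first follows by symmetry.

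Finally, write $q_v(p)=B(v,v,p,p)$, with $B$ multilinear and symmetric in each of the two pairs. Since $S_vv=0$, we have $B(v,v,v,p)=0$. Polarizing gives $q_v(p)=-2B(v,p,v,p)=q_p(v)$. With (14), this gives the last identity in (12). ∎

A *polygon* is a finite concatenation of line segments.

**Lemma 12.** *Polygons from $x$ of length at most $C|xy|$ end arbitrarily close to $y$.*

*Proof.* Let $Y$ be the closure of the set of endpoints of polygons from $x$. It is invariant under the flows. Suppose that $y\notin Y$, and minimize $d_y-\varepsilon|\pi-\pi(y)|^2$ on $Y\cap\bar B(y,2|xy|)$.

For small $\varepsilon$, the minimum is attained in the open ball. At that point $|Dd_y|=O(\varepsilon)$ and $X_v^2d_y\ge2\varepsilon$. But (11) gives $X_v^2d_y=O(\varepsilon^2)$, a contradiction.

By compactness and continuity of the flows, a polygon of length $\lesssim|xy|$ therefore reaches $B(y,|xy|/2)$. Iterating gives the lemma. ∎

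## 6. The gradient of the distance is Lipschitz

Equations (12) do not control rotation about the direction of motion. This section supplies that control.

**Lemma 13.** *If a circle $\sigma$ contains $x$ and $\omega'$, then $O(x,\cdot)$ is locally constant on $\sigma\setminus\{x,\omega'\}$. The same holds with the two variables exchanged.*

*Proof.* For disjoint arcs $[x,x']$ and $[y,y']$ of $\sigma$, put
$$H=O(x,y)\,O(x',y)^T\,O(x',y')\,O(x,y')^T .$$
Its conjugacy class does not depend on the charts. It suffices to prove that $H=I$, and then take $x'=\omega'$.

First suppose that both arcs are short. Use the chart $Z_y$ for the first variable and $Z_x$ for the second. Scale them so that $F(x,y)=0$ and both arcs have the same length $h$. Identify $E'$ with $E$ by $O(x,y)$. Then $S'=S$, $O(x,\cdot)=O(\cdot,y)=I$ and $H=O(x',y')$.

Along a circle, $|F_{st}|=e^{-2F}$. So we may orient $\sigma$ in the two charts to have the same velocity $v$. The points $x'$ and $y'$ then have parameters $\pm h$.

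Keep the line $x(s)$, but let $y(t)$ be the line through $y$ with a velocity $w$ such that $|w-v|=\varepsilon$. We have $P=0$ at $t=0$ and $P'=0$ at $s=0$. By (6) and (12),
$$O^Tv-v=2\int_0^sO^TS_v\int_0^te^{-2F}(Ow-v),$$
$$Ow-w=2\int_0^tOS_w\int_0^se^{-2F}(O^Tv-w).$$
Since $|Ow-v|=|O^Tv-w|$, both left sides are $O(\varepsilon h^2)$. Substituting this back gives
$$Ov-v=-2st\,S_v(w-v)+\varepsilon\,o(h^2),\qquad Ow-w=-2st\,S_w(w-v)+\varepsilon\,o(h^2).$$
The errors are uniform by compactness.

Subtract, divide by $\varepsilon$, and let $w\to v$. This gives $(H-I)u=o(h^2)$ for every unit $u\perp v$. The case $w=v$ gives $Hv=v$. Thus $\|H-I\|=o(h^2)$.

For general arcs, divide each into $n$ equal pieces. Then $H$ is a product of conjugates of the $n^2$ corresponding matrices, and each of these has $h=O(1/n)$. Hence $\|H-I\|\le n^2\,o(n^{-2})\to0$. ∎

**Lemma 14.** *There is $\eta\in(0,1)$ with the following property. Let $\ell$ be a line, and let $\delta=|\ell(0)\,y|$ be small. Put $n(s)=P(\ell(s),y)^\perp$, and suppose that $|n(s)|\le a/s^2$ for $s\le-1$. Then there is a function $n_0$ on $[-4,-2]$ with*
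$$\|n_0\|_{C^2}\lesssim a,\qquad|n-n_0|\lesssim a\delta^\eta .$$

*Proof.* Use the same chart for both variables. Let $v$ be the velocity of $\ell$, and let $m$ be the line of velocity $v$ through $y$. Normalize so that $\langle\pi\ell(t),v\rangle=\langle\pi m(t),v\rangle=t$. Then $y=m(b)$ with $|b|\le\delta$. For $s\le-1$ and $t\ge b$, put
$$\mathsf D(s,t)=|\ell(s)\,m(t)|,\qquad e=\mathsf D-(t-s)\ge0 .$$

*Step 1: the excess.* The function $e$ is nonincreasing in $t$ and convex in $s$. It tends to $0$ as $s\to-\infty$, because the Busemann functions of $\ell$ are linear in $\pi$. By (11),
$$e(-1,b)=\int_{-\infty}^{-1}(-1-s)\,\mathsf D\,\langle S_vn,n\rangle\,ds\lesssim a^2 .$$
Hence $e\lesssim a^2$ throughout. The triangle inequality also gives $e\le2\delta$.

*Step 2: the coefficients.* By convexity, $0\le e_s(-2,t)\le2\delta$. So (10) gives $\operatorname{dist}(m(t),\ell)\lesssim(1+t)\delta^{1/N}$. Comparing the values of $\langle\pi,v\rangle$ gives the same bound for $|m(t)\,\ell(t)|$.

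By Lemma 13, $O(\ell(s),\ell(t))$ is a constant $O_0$ for $s<t$. Since $O$ is Hölder, there is $\eta>0$ such that on $[-4,-2]\times[b,\infty)$
$$\|O(\ell(s),m(t))-O_0\|+\Big|\frac{\mathsf D}{t-s}-1\Big|\lesssim\delta^\eta. \tag{15}$$

*Step 3: an initial value.* Put $\chi=v-O^Tv$. By (6),
$$(\log\mathsf D)_{st}=\mathsf D^{-2}\big(1-|\chi|^2/2\big).$$
Since $\mathsf D\ge t-s$, it follows that
$$\frac{|\chi|^2}{2\mathsf D^2}\le-\Big(\log\frac{\mathsf D}{t-s}\Big)_{st}.$$
Integrate over $[-4,-2]\times[b,T]$. The four corner terms are $O(a^2)$ by Step 1, uniformly in $T$.

Let $\mathcal X=L^1\big([b,\infty),(1+t)^{-2}dt;E\big)$. By Cauchy–Schwarz, $\|\chi(s_0,\cdot)\|_{\mathcal X}\lesssim a$ for some $s_0\in[-4,-2]$.

*Step 4: a linear equation.* We have $P_t=\mathsf D^{-2}Ov$ and $Ov-v=O\chi$. Also $P\to0$ as $t\to\infty$. Hence (12) gives
$$\chi_s(s,t)=2O^TS_v\int_t^\infty\mathsf D^{-2}O\chi\,dt',\qquad n(s)=-\int_b^\infty\mathsf D^{-2}(O\chi)^\perp\,dt'. \tag{16}$$
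The first formula is a linear ordinary differential equation in $\mathcal X$, with bounded coefficients.

Replace $O$ by $O_0$ and $\mathsf D(s,t')$ by $t'-s$ in both formulas. The resulting operators are smooth in $s$, with uniform bounds. By (15), they differ from the original operators by $O(\delta^\eta)$ in norm.

Solve the new equation with the same value at $s_0$, and define $n_0$ by the new second formula. Gronwall's inequality gives both estimates. ∎

**Lemma 15.** *If $|\ell(0)\,y|=1$ and $P(\ell(0),y)=0$, then $|P(\ell(s),y)|\lesssim|s|$ for small $s$.*

*Proof.* Lemma 7 bounds the tangential component. Put $n(s)=P(\ell(s),y)^\perp$ and $\mathcal N(\rho)=\max_{|s|\le\rho}|n(s)|$.

For small $\rho$, invert at $z=\ell(\rho)$ and multiply the metric by $3\rho$. The circle becomes a line with parameter $\tau=3\rho/(s-\rho)$. The point $y$ is at distance $O(\rho)$ from its origin $\omega$. The half-line $\tau\le-1$ corresponds to $s\in[-2\rho,\rho)$, and the interval $[-4,-2]$ corresponds to $[-\rho/2,\rho/4]$.

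Along $\ell$, the gradient of $\log d_z$ is tangential. So the normal component in the new chart is $3\rho\,\tau^{-2}\,Un(s)$, where $U$ is the isometric transition between the two charts. By Lemma 13, $U$ is constant on $s<\rho$.

Apply Lemma 14 with $a=3\rho\,\mathcal N(2\rho)$, and return to the original chart. We obtain $n_0$ on $[-\rho/4,\rho/4]$ with
$$|n-n_0|\lesssim\rho^\eta\mathcal N(2\rho),\qquad\rho|n_0'|+\rho^2|n_0''|\lesssim\mathcal N(2\rho). \tag{17}$$

Since $n(0)=0$, this gives $\mathcal N(\theta\rho)\lesssim(\theta+\rho^\eta)\mathcal N(2\rho)$ for $\theta\le1/4$. Fixing a sufficiently small $\theta$ and iterating, we get $\mathcal N(\rho)\lesssim\rho^{1-\eta/4}$.

Now use (17) with $|s|=\rho^{1+\eta/2}$. It gives
$$|n(2s)-2n(s)|\lesssim\rho^{1+3\eta/4}=|s|^{1+\eta'}$$
for some $\eta'>0$. Summing over dyadic scales shows that $n(s)/s$ is uniformly bounded. ∎

**Proposition 16.** *If $|xx'|/|xy|$ is small, then $|P(x',y)-P(x,y)|\lesssim|xx'|/|xy|^2$.*

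*Proof.* We may assume that $|xy|=1$. Put $r=|xx'|$.

First suppose that $x$ and $x'$ lie on a line. In $Z_x$, move from $y$ along a segment of length $|P(x,y)|\le1$ to a point $\tilde y$ with $P(x,\tilde y)=0$. Then $|x\tilde y|\ge1/2$ or $\tilde y=\omega$. Lemma 15, rescaled, gives $|P(x',\tilde y)|\lesssim r$. Moreover,
$$|P(x',y)-P(x',\tilde y)|\le|y\tilde y|_{x'}\le(1+Cr)|P(x,y)|.$$
Thus $|P(\cdot,y)|$ is Lipschitz along lines, with constant $\lesssim d_y^{-2}$. By Lemma 12, it is locally Lipschitz with the same kind of bound.

Now let $x'$ be arbitrary, and let $y,y'$ lie in the annulus $1\le d_x\le2$. In the chart $Z_{y'}$, the gradient at $x$ of the logarithm of the distance to $y$ has length $|xy'|^2\,|P(x,y)-P(x,y')|$. Applying the preceding paragraph in that chart gives
$$|P(x',y)-P(x',y')|=|P(x,y)-P(x,y')|+O(r).$$
So the inner products of the vectors $P(x,y)$, for $y$ in the annulus, change by $O(r)$ when $x$ is replaced by $x'$.

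Define linear maps $U_j$ by $U_je_i=-2^jP(x',x\cdot2^je_i)$. Since $P(x,x\cdot e_i)=-e_i$, we get $U_0^TU_0=I+O(r)$ and
$$P(x',y)=U_0P(x,y)+O(r)$$
on the annulus. The same statement at scale $2^j$ gives $U_{j+1}=U_j+O(2^{-j}r)$. By Lemma 5, $U_j\to I$. Hence $U_0=I+O(r)$. ∎

## 7. Homogeneity

**Proposition 17.** *Each chart has a bilinear map $L:E\times E\to\operatorname{End}E$ such that, along every line $x(s)$ of velocity $v$,*
$$A_s=L(v,P)\,A. \tag{18}$$
*For any two charts, some linear isometry identifies their maps $L$.*

*Proof.* By Proposition 16, Lemma 10 now applies to the full Hessian.

Fix $v$. The harmonic maps (8) are $O(|y\omega|_x^2)$ as $s\to0$. For almost every $x$ they converge on a countable dense set, and hence locally in $C^1$. Their limit is $T+(2-Q)\langle P,v\rangle P$, where $T(y)=\partial_sP(x\cdot sv,y)|_{s=0}$.

By Lemma 10, for almost every $x$ the differential of $T$ in $Z_x$ is an affine function of $P$. It vanishes at $\omega$, so it is a linear function $L_{x,v}(P)$. The maps $L_{x,v}$ are uniformly bounded. Integrating in $s$ and differentiating in $y$, we obtain on almost every pair of lines
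$$A_s=L_{x,v}(P)\,A,\qquad A_t=A\,L'_{y,w}(P')^T .$$

Equate the distributions $A_{st}$ and $A_{ts}$. The terms $L(P)\,A\,L'(P')^T$ cancel, leaving
$$L_{x,v}(Ow)\,O=O\,L'_{y,w}(O^Tv)^T. \tag{19}$$
As with (14), fixing a generic $y$ shows that $L_{x,v}$ has a version that is continuous in $x$ and linear in $v$. The same holds for $L'$, so (19) holds everywhere. Taking $y=\omega$ shows that $L$ is independent of $x$. By continuity, (18) holds on all lines.

Finally, (19) expresses $L$ in terms of $L'$ and the isometry $O$. Comparing two charts with the same third chart gives the last assertion. ∎

### Proof of Theorem B

By Proposition 11, $Q-1=\operatorname{tr}S_v\ge k-1$, and $S_v=0$ if $k=1$. Since $Q>1$, we have $Q\ge k\ge2$.

**The case $Q=2$.** Here $k=2$ and $S_v$ is the projection to $v^\perp$. Along a line, (11) gives $\lambda\lambda''\le1-\lambda'^2$. So the nonnegative function
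$$\lambda(t)^2-\langle\pi\ell(t)-\pi y,v\rangle^2$$
is concave on $\mathbb R$, and hence constant. Therefore $d_y^2-|\pi-\pi y|^2$ is constant along all lines, and so it vanishes. Thus $\pi$ is an isometry onto $\mathbb R^2$, and we are done.

**The case $Q>2$.** Take two charts, and identify their spaces $E$ so that their maps $L$ agree. For a finite sequence $W=(v_1,\dots,v_j)$ of vectors, write $o\cdot W$ for $(\cdots(o\cdot v_1)\cdots)\cdot v_j$. We claim that for all base points $o$ and $\tilde o$ in the two charts,
$$|o,\ o\cdot W|=|\tilde o,\ \tilde o\cdot W|. \tag{20}$$

Let $x(s)$ be the polygon from $o$ described by $W$. For a unit vector $u$, put $y(t)=o\cdot(u/t)$, with $y(0)=\omega$. This is a line of $Z_o$. As long as $y([0,t])$ misses the polygon, $P=P(x(s),y(t))$ satisfies
$$(P_t)_s=L(\dot x,P)\,P_t,\qquad P(s,0)=0,\qquad P(0,t)=-tu .$$
Viewed as an equation for $P_t(s,\cdot)$ in a space of continuous functions, this is an ordinary differential equation with locally Lipschitz right side. Its solution is unique, so it is the same in both charts.

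By (6), $|P_t|=|o\,y|^2/|xy|^2$. Thus the distances $|x(s)\,y(t)|$ agree in the two charts. In particular, $y$ cannot meet the polygon earlier in the second chart than in the first. We have proved:

$(\ast)$ If $T>0$ and the ray $o\cdot[T,\infty)u$ misses the polygon, then $|o\cdot W,\ o\cdot Tu|=|\tilde o\cdot W,\ \tilde o\cdot Tu|$.

Let $\Pi$ be the image of the polygon. Its $r$-neighbourhood has measure $O(r^{Q-1})$. The points $o'$ for which $o'\cdot[0,R]u$ meets $\Pi$ are covered by $O(R/r)$ flow translates of this neighbourhood. Since $Q>2$, they form a null set. So the points $o'$ whose ray $o'\cdot[0,\infty)u$ misses $\Pi$ form a dense set. This set is also open.

By Lemma 12, for any $\varepsilon>0$ there is such a point $o'=o\cdot V$, where $V$ has length less than $\varepsilon$. Apply $(\ast)$ at the base points $o\cdot V$ and $\tilde o\cdot V$, with $T=2\varepsilon$. Use the polygon that traverses $V$ backwards and then follows $W$. Letting $\varepsilon\to0$ proves (20).

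Since the base points in (20) are arbitrary, the map $o\cdot W\mapsto\tilde o\cdot W$ is well defined and preserves distances. By Lemma 12, it extends to an isometry of the first chart onto the second. This isometry extends to a Möbius homeomorphism of $Z$ that takes $(\omega,o)$ to $(\tilde\omega,\tilde o)$.

Hence the Möbius group of $Z$ is 2-transitive. Apply (T4) to a chart. The exponent $\alpha$ equals $1$, because the chart contains lines. ∎

### Proof of Theorem A

If $\Gamma$ acts cocompactly on an embedded rank one symmetric space, then equality holds by Pansu's computation of the conformal dimension [P].

Conversely, suppose that $Q=\dim_H\Lambda=\operatorname{Cdim}\partial\Gamma$. Since $\Gamma$ is non-elementary, $Q>0$. If $\Lambda$ had topological dimension $0$, then $\Gamma$ would be virtually free and $\operatorname{Cdim}\partial\Gamma$ would be $0$. So $\Lambda$ has topological dimension at least $1$, and $Q\ge1$.

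If $Q=1$, the Hausdorff and topological dimensions of $\Lambda$ both equal $1$. In this case [BK2] gives an invariant copy of $\mathbb H^2$ with compact quotient.

If $Q>1$, then $\Lambda$ satisfies the hypotheses of Theorem B, by [B1, Co, FS]. So it is Möbius equivalent to $\partial S$ for a rank one symmetric space $S$. By (T5), $S$ embeds isometrically in $X$ with boundary $\Lambda$. Its image is the union of the geodesics with both endpoints in $\Lambda$. This set is $\Gamma$-invariant, and its quotient is compact by convex cocompactness. ∎

## References

- [AG] U. Abresch, D. Gromoll, *On complete manifolds with nonnegative Ricci curvature*, J. Amer. Math. Soc. 3 (1990).
- [BK1] M. Bonk, B. Kleiner, *Rigidity for quasi-Möbius group actions*, J. Differential Geom. 61 (2002).
- [BK2] M. Bonk, B. Kleiner, *Rigidity for quasi-Fuchsian actions on negatively curved spaces*, Int. Math. Res. Not. (2004).
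- [BK3] M. Bonk, B. Kleiner, *Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary*, Geom. Topol. 9 (2005).
- [B1] M. Bourdon, *Structure conforme au bord et flot géodésique d'un CAT(−1)-espace*, Enseign. Math. 41 (1995).
- [B2] M. Bourdon, *Sur le birapport au bord des CAT(−1)-espaces*, Publ. Math. IHÉS 83 (1996).
- [Bo] R. Bowen, *Hausdorff dimension of quasi-circles*, Publ. Math. IHÉS 50 (1979).
- [BS] S. Buyalo, V. Schroeder, *Möbius characterization of the boundary at infinity of rank one symmetric spaces*, Geom. Dedicata 172 (2014).
- [Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).
- [CKS] J. Cheeger, B. Kleiner, A. Schioppa, *Infinitesimal structure of differentiability spaces, and metric differentiation*, Anal. Geom. Metr. Spaces 4 (2016); arXiv:1503.07348.
- [Co] M. Coornaert, *Mesures de Patterson–Sullivan sur le bord d'un espace hyperbolique au sens de Gromov*, Pacific J. Math. 159 (1993).
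- [DK] G. C. David, K. Kinneberg, *Rigidity for convex-cocompact actions on rank-one symmetric spaces*, Geom. Topol. 22 (2018).
- [FL] D. Freeman, E. Le Donne, *Toward a quasi-Möbius characterization of invertible homogeneous metric spaces*, Rev. Mat. Iberoam. 37 (2021); arXiv:1812.03313.
- [FS] T. Foertsch, V. Schroeder, *Hyperbolicity, CAT(−1)-spaces and the Ptolemy inequality*, Math. Ann. 350 (2011).
- [H] U. Hamenstädt, *Entropy-rigidity of locally symmetric spaces of negative curvature*, Ann. of Math. 131 (1990).
- [HK] J. Heinonen, P. Koskela, *Quasiconformal maps in metric spaces with controlled geometry*, Acta Math. 181 (1998).
- [MS] R. Miao, V. Schroeder, *A flat strip theorem for Ptolemaic spaces*, arXiv preprint (2012).
- [P] P. Pansu, *Dimension conforme et sphère à l'infini des variétés à courbure négative*, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).
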